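\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The Coulomb gap in arbitrary external potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider classical electrons on a lattice in dimension $d=2$ or $3$, with repulsion $|x-y|^{-1}$, in equilibrium at temperature $T$. We prove that a Coulomb gap opens in every external potential, with or without disorder: the single-particle density of states at the Fermi level is at most $T^{\frac{2d}3-1-o(1)}$ as $T\to0$, uniformly in the potential and in the volume. We also show that the exponent $\frac{2d}3-1$ is optimal in the thermodynamic limit. For independent random site energies we improve it to $\frac23(d-1)$.
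\end{abstract}

\maketitle

\section{Introduction and main result}

The standard model of localized electrons with Coulomb repulsion assigns to the set $\omega\subset X$ of occupied sites the energy
\begin{equation}\label{eq:H}
H(\omega)=\sum_{x\in\omega}\phi_x+\sum_{\{x,y\}\subset\omega}\frac1{|x-y|}\,.
\end{equation}
Here $d\in\{2,3\}$, the second sum is over pairs of distinct points, and $X\subset\R^d$ is a finite set whose points have mutual distances at least $1$. The main example is $\Lambda_\ell:=\{0,\ldots,\ell-1\}^d$. The external potential $\phi\in\R^X$ includes the site energies, the potential of a neutralizing background and the chemical potential, so the Fermi level is at zero. The \emph{single-particle energy} of a site $x$ is
$$
e_x(\omega):=H(\omega\cup\{x\})-H(\omega\setminus\{x\})=\phi_x+\sum_{y\in\omega\setminus\{x\}}\frac1{|x-y|}\,.
$$

Following work of Pollak \cite{Po}, Efros and Shklovskii \cite{EfSh,Ef1} predicted that the density of the numbers $e_x$ vanishes at the Fermi level. This is the \emph{Coulomb gap}; see \cite{ShEf,EfSkSh,Sh} for the physics and its history. Their starting point is that in a ground state
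\begin{equation}\label{eq:ES}
e_y-e_x\geq|x-y|^{-1}\qquad\text{if $x$ is occupied and $y$ is empty}\,.
\end{equation}
If the sites with $|e_x|\leq E$ of both kinds are evenly mixed, their density is therefore $O(E^d)$, which corresponds to a density of states $O(E^{d-1})$. At temperature $T>0$ the gap is partly filled, and in disordered systems the density of states at the Fermi level is predicted to be of order $T^{d-1}$ \cite{LeNgShEf,MoRa,MuPa}. Some simulations confirm this exponent \cite{GoPa} and others find larger ones \cite{SaScVo}; see the discussion in \cite{AmOrIm}. Simulations and mean-field theories indicate that a gap opens also in the absence of disorder \cite{Ef2,PaDo,Pr,Ra}.

As far as we know, the literature contains no proof that the density of states at the Fermi level tends to zero with $T$, with or without disorder. Inequality \eqref{eq:ES} is not enough, since it puts no restriction on sites of equal occupation, and such sites are known from simulations to cluster \cite{DaLeRi}. Indeed, for $\phi\equiv0$ the empty set is a ground state in which \emph{all} $e_x$ vanish.

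In this paper we prove that in thermal equilibrium the gap is always present, and we determine the best exponent that holds for all potentials. Let
$$
\mu(\omega):=\frac{e^{-H(\omega)/T}}{\sum_{\omega'\subset X}e^{-H(\omega')/T}}
$$
be the Gibbs measure and $\langle\cdot\rangle$ the corresponding expectation. We measure the density of states at the Fermi level with the thermal resolution $T$, that is, by
$$
g_T(X,\phi):=\frac1{|X|}\sum_{x\in X}\Big\langle\frac1{2T}\,e^{-|e_x|/T}\Big\rangle\,.
$$
In particular, the expected fraction of sites with $|e_x|\leq T$ is at most $2e\,T g_T(X,\phi)$. The largest possible density of states in the thermodynamic limit is
$$
G(T):=\limsup_{\ell\to\infty}\ \sup_{\phi}\ g_T(\Lambda_\ell,\phi)\,.
$$

\begin{theorem}\label{main}
Let $d\in\{2,3\}$. Then
\begin{equation}\label{eq:main}
\lim_{T\to0}\frac{\ln G(T)}{\ln T}=\frac{2d}3-1\,.
\end{equation}
More precisely, there are constants $c,C>0$ and, for each $\epsilon>0$, a constant $C_\epsilon$ such that for all $0<T\leq c$ and $\ell\geq C/T$,
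\begin{equation}\label{eq:twosided}
c\,T^{\frac{2d}3-1}\Big(\ln\frac1T\Big)^{-\frac d3}\leq\sup_\phi\, g_T(\Lambda_\ell,\phi)\leq C_\epsilon\,T^{\frac{2d}3-1-\epsilon}\,.
\end{equation}
\end{theorem}

\begin{remarks}
(a) The exponent is $\frac13$ for $d=2$ and $1$ for $d=3$. The upper bound applies to the model without disorder, for any uniform background and any chemical potential, and to every single realization of a disordered model.\\
(b) The upper bound is local and does not use the lattice structure. It holds in each cube of side $1/T$, for any set $X$ as above; see \eqref{eq:upper}.\\
(c) By the lower bound, the Efros--Shklovskii estimate $O(T^{d-1})$ does not hold uniformly in the potential. The potentials that we construct depend on $T$ and $\ell$. For a given potential the decay may be much faster.\\
(d) For independent $\phi_x$ with bounded densities, as in the model of Efros \cite{Ef1}, we prove in Theorem \ref{random} the stronger bound $\mathbb E\,g_T\lesssim T^{\frac23(d-1)-\epsilon}$ at every strength of the disorder. This falls short of the predicted exponent $d-1$, which we do not prove.\\
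(e) All our results concern the grand canonical ensemble at positive temperature. The example $\phi\equiv0$ shows that Theorem \ref{main} has no analogue for ground states.
\end{remarks}

We now describe the ideas of the proof. Call a site soft if $|e_x|$ is not much larger than $T$. Changing the occupation of a soft site produces a second configuration of comparable probability, in which the same site is again soft. Thus we have to count edges in a graph of configurations, and each edge may be charged to either of its two ends. One configuration can have very many soft sites. The point is that, for most edges, this cannot happen at both ends.

To show this we use the stability of typical configurations under changes of three and four occupation numbers. These charge--dipole and dipole--dipole conditions go back to \cite{Ef1,BaShEf}. We apply them scale by scale. The first one forces the sets of soft sites at the two ends of an edge to extend in orthogonal directions, and the second one prevents them from branching on nearby scales. Both conclusions require that a soft site have neighbors in a given direction and in the opposite one. We achieve this by splitting off the edges for which some direction is missing, in the spirit of the cone criterion for Lipschitz graphs \cite[Chapter 15]{Ma}.

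The origin of the exponent is easiest to see from the lower bound. In a cube of side $1/T$ place $M^d$ traps at distance $r=(TM)^{-1}$, each with $a^d$ sites and one electron. Moving an electron within its trap changes the energies in the neighboring traps by about $a/r^2$, so all electrons can be soft if $a\ll Tr^2$. An electron can be removed in $M^d$ ways and put back in $a^d$ ways. These numbers balance when $a=M\approx T^{-1/3}$, which gives $T^{-d/3}$ soft sites per cube.

We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on $d$ and, when they are present, on $\epsilon$ and on the bound for the densities in Theorem \ref{random}.

\section{Upper bound}

This section contains the proof of the following local estimate. For every $\epsilon>0$, all $X$ and $\phi$, all $0<T\leq1$ and every cube $Q$ of side $1/T$,
\begin{equation}\label{eq:upper}
\sum_{x\in X\cap Q}\big\langle e^{-|e_x|/T}\big\rangle\lesssim T^{-\frac d3-\epsilon}\,.
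\end{equation}
For $\ell\geq1/T$ the set $\Lambda_\ell$ is covered by at most $(2\ell T)^d$ such cubes, so \eqref{eq:upper} implies the upper bound in \eqref{eq:twosided}.

\subsection{Two stability inequalities}\label{sec:stability}

Given $\omega\subset X$, put $q_x=1$ for $x\notin\omega$ and $q_x=-1$ for $x\in\omega$. For every $S\subset X$ we have
\begin{equation}\label{eq:flip}
\Delta_\omega(S):=H(\omega\sd S)-H(\omega)=\sum_{x\in S}q_xe_x(\omega)+\sum_{\{x,y\}\subset S}\frac{q_xq_y}{|x-y|}\,,
\end{equation}
where $\sd$ denotes the symmetric difference.

Fix $\tau>0$ and a set $Y\subset X$ with $\diam Y\leq1/\tau$. We call $\omega\subset X$ \emph{stable} if $\Delta_\omega(S)\geq-\tau$ for all $S\subset Y$ with $|S|\leq4$. An \emph{edge} is a pair $a=(a^-,a^+)$ of subsets of $X$ such that $a^+=a^-\cup\{x_a\}$ for some $x_a\in Y\setminus a^-$. It is \emph{soft} if both of its ends $a^\pm$ are stable and $|H(a^+)-H(a^-)|\leq\tau$. For $\sigma\in\{+,-\}$, two distinct edges $a,b$ are \emph{$\sigma$-adjacent} if $a^\sigma=b^\sigma$; in this case $x_a\neq x_b$. They are \emph{adjacent} if they are $\sigma$-adjacent for one of the two signs.

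\begin{lemma}\label{stability}
Let $a,b,a'$ be soft edges such that $b$ is $\sigma$-adjacent to $a$ and $a'$ is $(-\sigma)$-adjacent to $a$. Put $u=x_b-x_a$ and $h=x_{a'}-x_a$. Then
\begin{equation}\label{eq:chargedipole}
\frac1{|u-h|}-\frac1{|u|}\leq4\tau\,.
\end{equation}
If, in addition, $b'$ is a soft edge that is $(-\sigma)$-adjacent to $b$, with $x_{b'}\neq x_{a'}$, and if $h'=x_{b'}-x_b$, then
\begin{equation}\label{eq:dipoledipole}
\frac1{|u|}+\frac1{|u+h'-h|}-\frac1{|u+h'|}-\frac1{|u-h|}\geq-5\tau\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega=a^\sigma=b^\sigma$. In this configuration $q$ has one sign at $x_a,x_b$ and the opposite sign at $x_{a'},x_{b'}$. By \eqref{eq:flip} and the stability of $\omega$, disjoint sets $S,S'\subset Y$ with $|S|+|S'|\leq4$ satisfy
$$
-\tau\leq\Delta_\omega(S\cup S')=\Delta_\omega(S)+\Delta_\omega(S')+\sum_{x\in S,\,y\in S'}\frac{q_xq_y}{|x-y|}\,.
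$$
Take $S=\{x_a,x_{a'}\}$. Then $\omega\sd S$ is reached from $\omega$ along the two soft edges $a$ and $a'$, so $\Delta_\omega(S)\leq2\tau$. The choice $S'=\{x_b\}$, for which $\Delta_\omega(S')\leq\tau$, gives \eqref{eq:chargedipole}. The choice $S'=\{x_b,x_{b'}\}$, for which $\Delta_\omega(S')\leq2\tau$, gives \eqref{eq:dipoledipole}.
\end{proof}

\subsection{Decomposition into regular families}

We say that a sequence of unit vectors in $\R^d$ is \emph{transversal} if each vector has distance at least $\frac12$ from the linear span of its predecessors. Fix $0<\theta\leq\frac1{100}$ with the following property: if $v_1,\ldots,v_k$ and $v_1',\ldots,v_l'$ are transversal, then
\begin{equation}\label{eq:theta}
|v_i\cdot v_j'|\leq3\theta\ \text{ for all } i,j\qquad\text{implies}\qquad k+l\leq d\,.
\end{equation}
Such a $\theta$ exists by compactness, because for $\theta=0$ the $k+l$ vectors are linearly independent. We write $\hat u=u/|u|$ and fix a map $\pi:\mathbb S^{d-1}\to\mathbb S^{d-1}$ with finite range such that $|\pi(v)-v|\leq\theta$ and $\pi(-v)=-\pi(v)$.

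Let $n\in\N$ and $\lambda\geq\lambda_0$, where $\lambda_0$ is a large constant depending only on $d$. Consider the length scales
$$
\rho_i:=\tau^{-1}\lambda^{-i}\,,\qquad i=0,\ldots,n\,.
$$
Up to and including Lemma \ref{degree}, a \emph{family} is a set $\mathcal F$ of soft edges such that $|x_a-x_b|>\rho_n$ for all adjacent $a,b\in\mathcal F$. An ordered pair $(a,b)$ in $\mathcal F$ has \emph{type} $(\sigma,i,v)$ if $a$ and $b$ are $\sigma$-adjacent and $u=x_b-x_a$ satisfies
$$
\rho_{i+1}<|u|\leq\rho_i\qquad\text{and}\qquad\pi(\hat u)=v\,.
$$
Every adjacent pair has exactly one type, with $0\leq i<n$. Let $P(\mathcal F)$ be the set of types that occur in $\mathcal F$, and let
$$
D_i^\sigma:=\{v:\ (\sigma,i,v)\in P(\mathcal F)\}\,.
$$
Exchanging $a$ and $b$ shows that $D_i^\sigma=-D_i^\sigma$. We call $\mathcal F$ \emph{regular} if the following holds for both signs $\sigma$ and all $j\geq i+2$.
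\begin{itemize}
\item[(R1)] If $j\leq2i-2$, then $|v\cdot v'|\leq3\theta$ for all $v\in D_i^\sigma$ and $v'\in D_j^{-\sigma}$.
\item[(R2)] If $2j\leq3i-3$, then $D_i^\sigma$ or $D_j^{-\sigma}$ is empty.
\end{itemize}
Note that every pair $(i,j)$ to which (R2) applies is also covered by (R1).

Let $\mathcal F_*$ be the set of those $a\in\mathcal F$ such that for every $t\in P(\mathcal F)$ there is a $b\in\mathcal F$ for which $(a,b)$ has type $t$.

\begin{lemma}\label{saturated}
If $P(\mathcal F_*)=P(\mathcal F)$, then $\mathcal F$ is regular.
\end{lemma}

\begin{proof}
We may assume that $P(\mathcal F)$, and hence $\mathcal F_*$, is not empty.

Let $i,j,v,v'$ be as in (R1) and pick $a\in\mathcal F_*$. There are $b,a'\in\mathcal F$ such that $(a,b)$ has type $(\sigma,i,v)$ and $(a,a')$ has type $(-\sigma,j,v')$. In the notation of Lemma \ref{stability} we have $|h|/|u|\leq\rho_j/\rho_{i+1}\leq\lambda^{-1}$, and so
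$$
\frac1{|u-h|}-\frac1{|u|}=\frac{|h|}{|u|^2}\big(\hat u\cdot\hat h+O(\lambda^{-1})\big)\,.
$$
Since $\tau|u|^2/|h|\leq\tau\rho_i^2/\rho_{j+1}=\lambda^{j+1-2i}\leq\lambda^{-1}$, inequality \eqref{eq:chargedipole} gives $\hat u\cdot\hat h\leq C\lambda^{-1}$. Hence $v\cdot v'\leq2\theta+C\lambda^{-1}\leq3\theta$ if $\lambda_0$ is large. The same bound holds with $-v'\in D_j^{-\sigma}$ in place of $v'$, which proves (R1).

Now let $i,j$ be as in (R2) and suppose that $v\in D_i^\sigma$ and $v'\in D_j^{-\sigma}$. By assumption there is a pair $(a,b)$ of type $(\sigma,i,v)$ with both $a$ and $b$ in $\mathcal F_*$. We can therefore choose $a',b'\in\mathcal F$ such that $(a,a')$ has type $(-\sigma,j,v')$ and $(b,b')$ has type $(-\sigma,j,-v')$. Then $|h|,|h'|\leq|u|/\lambda$, and in particular $x_{a'}\neq x_{b'}$. The left side of \eqref{eq:dipoledipole} equals
$$
\int_0^1\!\!\int_0^1\partial_s\partial_t\,\frac1{|u+sh'-th|}\,ds\,dt
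=\frac{|h||h'|}{|u|^3}\Big(\hat h\cdot\hat h'-3(\hat u\cdot\hat h)(\hat u\cdot\hat h')+O(\lambda^{-1})\Big).
$$
Here $\hat h\cdot\hat h'\leq-1+2\theta$, while $|\hat u\cdot\hat h|$ and $|\hat u\cdot\hat h'|$ are at most $5\theta$ by (R1). For large $\lambda_0$ the expression is therefore at most
$$
-\frac{\rho_{j+1}^2}{2\rho_i^3}=-\frac\tau2\,\lambda^{3i-2j-2}\leq-\frac{\tau\lambda}2<-5\tau\,.
$$
This contradicts \eqref{eq:dipoledipole} and proves (R2).
\end{proof}

\begin{corollary}\label{decomposition}
Every family $\mathcal F$ is a union of at most $(|P(\mathcal F)|+1)!$ regular families.
\end{corollary}

\begin{proof}
We use induction on $p=|P(\mathcal F)|$. If $\mathcal F$ is regular, which is the case for $p=0$, there is nothing to prove. Otherwise $|P(\mathcal F_*)|<p$ by Lemma \ref{saturated}. For $t\in P(\mathcal F)$ let $\mathcal F_t$ be the set of all $a\in\mathcal F$ such that no pair $(a,b)$ with $b\in\mathcal F$ has type $t$. Then $t\notin P(\mathcal F_t)$, so $|P(\mathcal F_t)|<p$ as well. The $p+1$ families $\mathcal F_*$ and $\mathcal F_t$ cover $\mathcal F$, and each of them is a union of at most $p!$ regular families.
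\end{proof}

\subsection{Counting soft edges}

We show next that a regular family has small degrees on one of its two sides.

\begin{lemma}\label{degree}
If $\mathcal F$ is regular, then there is a sign $\sigma$ such that
$$
|\{a\in\mathcal F:\ a^\sigma=\omega\}|\leq C^n\lambda^{\frac{dn}3+24}\qquad\text{for all }\omega\subset X\,,
$$
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $k_i^\sigma\in\{0,\ldots,d\}$ be the maximal length of a transversal sequence in $D_i^\sigma$, and let $V_i^\sigma$ be the span of such a sequence. Every element of $D_i^\sigma$ has distance less than $\frac12$ from $V_i^\sigma$. By (R1), (R2) and \eqref{eq:theta}, we have for both signs and all $j\geq i+2$,
\begin{equation}\label{eq:ranks}
k_i^\sigma+k_j^{-\sigma}\leq d\ \ \text{if } j\leq2i-2\,,\qquad k_i^\sigma k_j^{-\sigma}=0\ \ \text{if }2j\leq3i-3\,.
\end{equation}
By an elementary argument, given in Lemma \ref{sequences} in the appendix, it follows that $\sum_ik_i^\sigma\leq\frac{dn}3+24$ for one of the two signs. Fix this $\sigma$.

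Given $\omega$, let $E=\{x_a:\ a\in\mathcal F,\ a^\sigma=\omega\}$, and let $N_i$ be the largest cardinality of a subset of $E$ of diameter at most $\rho_i$. We have to bound $N_0=|E|$, and we know that $N_n\leq1$. Let $E'\subset E$ have diameter at most $\rho_i$, and let $E''\subset E'$ be a maximal subset with mutual distances greater than $\rho_{i+1}$. For any difference $u\neq0$ of points of $E''$, the vector $\hat u$ has distance at most $\frac12+\theta$ from $V_i^\sigma$. Thus the orthogonal projection onto $V_i^\sigma$ reduces distances in $E''$ by at most a factor of $2$, and a comparison of volumes gives $|E''|\lesssim\lambda^{k_i^\sigma}$. The closed balls of radius $\rho_{i+1}$ around the points of $E''$ cover $E'$, and each ball is a union of boundedly many sets of diameter at most $\rho_{i+1}$. Hence $N_i\leq C\lambda^{k_i^\sigma}N_{i+1}$, and the lemma follows by iteration.
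\end{proof}

The next proposition collects what we have proved so far. For a probability measure $\nu$ on the subsets of $X$ we put
$$
w_\nu(a):=\min\{\nu(a^-),\nu(a^+)\}\,.
$$

\begin{proposition}\label{counting}
Let $\epsilon>0$ and $0<\delta\leq1/\tau$. Let $\mathcal F$ be a set of soft edges such that $|x_a-x_b|>\delta$ for all adjacent $a,b\in\mathcal F$. Then, for every probability measure $\nu$,
$$
\sum_{a\in\mathcal F}w_\nu(a)\lesssim(\tau\delta)^{-\frac d3-\epsilon}\,.
$$
\end{proposition}

\begin{proof}
Take $n=\lceil24/\epsilon\rceil$ and $\lambda=\lambda_0(\tau\delta)^{-1/n}$. Then $\rho_n\leq\delta$, so $\mathcal F$ is a family. The number of possible types depends only on $d$ and $\epsilon$. By Corollary \ref{decomposition} we may thus assume that $\mathcal F$ is regular. With $\sigma$ from Lemma \ref{degree},
\[
\sum_{a\in\mathcal F}w_\nu(a)\leq\sum_{a\in\mathcal F}\nu(a^\sigma)\leq C^n\lambda^{\frac{dn}3+24}\lesssim(\tau\delta)^{-\frac d3-\epsilon}\,.\qedhere
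\]
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{main}}\label{sec:proofupper}

Since $|X\cap Q|\lesssim T^{-d}$, it is enough to prove \eqref{eq:upper} for small $T$. We choose
$$
\tau:=5d\,T\ln\frac1T\leq1\,.
$$
The set $X\cap Q$ is a union of $O((\ln\frac1T)^d)$ sets of diameter at most $1/\tau$. Logarithmic factors can be absorbed by changing $\epsilon$, so it suffices to bound the sum over one such set $Y$.

For an edge $a$, the number $e_{x_a}$ has the same value at both ends, and $e^{-|e_{x_a}|/T}$ is the quotient of the smaller and the larger of the probabilities $\mu(a^\pm)$. Consequently,
\begin{equation}\label{eq:edges}
\sum_aw_\mu(a)\leq\sum_{x\in Y}\big\langle e^{-|e_x|/T}\big\rangle\leq2\sum_aw_\mu(a)\,,
\end{equation}
where $a$ runs over all edges. Each configuration is an end of exactly $|Y|$ edges. Hence the edges with $|H(a^+)-H(a^-)|>\tau$ contribute at most $|Y|e^{-\tau/T}$ to $\sum_aw_\mu(a)$. Next, for each $S\subset Y$,
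$$
\mu\big(\{\omega:\ \Delta_\omega(S)<-\tau\}\big)\leq e^{-\tau/T}\sum_\omega\mu(\omega\sd S)=e^{-\tau/T}\,.
$$
Thus the unstable configurations have probability $O(|Y|^4e^{-\tau/T})$, and the edges with an unstable end contribute $O(|Y|^5e^{-\tau/T})$. Since $|Y|\lesssim T^{-d}$ and $e^{-\tau/T}=T^{5d}$, we find
\begin{equation}\label{eq:reduction}
\sum_{x\in Y}\big\langle e^{-|e_x|/T}\big\rangle\lesssim1+\sum_{a\ \mathrm{soft}}w_\mu(a)\,.
\end{equation}
Proposition \ref{counting} applies to the set of all soft edges with $\delta=\frac12$. Since $\tau\geq T$, this proves \eqref{eq:upper}.
\qed

\subsection{The case of independent site energies}

Randomness prevents soft sites from being very close to each other. This allows us to use Proposition \ref{counting} with a larger $\delta$.

\begin{theorem}\label{random}
Let the $\phi_x$, $x\in X$, be independent random variables with densities bounded by a constant $\kappa$. Then for all $\epsilon>0$, all $0<T\leq1$ and every cube $Q$ of side $1/T$,
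$$
\mathbb E\sum_{x\in X\cap Q}\big\langle e^{-|e_x|/T}\big\rangle\lesssim T^{-\frac{d-1}3-\epsilon}\,.
$$
In particular, $\mathbb E\,g_T(\Lambda_\ell,\phi)\lesssim T^{\frac23(d-1)-\epsilon}$ for $\ell\geq1/T$.
\end{theorem}

The $\phi_x$ need not be identically distributed, so any deterministic background is allowed.

\begin{proof}
Let $T$ be small and let $\tau$ and $Y$ be as in Subsection \ref{sec:proofupper}. We first prove a bound in the spirit of Wegner's estimate \cite{We}, namely, for $A\subset X$,
\begin{equation}\label{eq:wegner}
\mathbb E\,\mu\big(|e_x|\leq\tau\text{ for all }x\in A\big)\leq(4\kappa\tau)^{|A|}\,.
\end{equation}
The $\mu$-probability of this event is at most the sum, over $A'\subset A$, of its conditional probabilities given $\omega\cap A=A'$. The conditional measures do not depend on $(\phi_x)_{x\in A}$, and $e_x(\omega)-\phi_x$ does not depend on $\phi$. Integrating first over $(\phi_x)_{x\in A}$, we see that each of the $2^{|A|}$ terms has expectation at most $(2\kappa\tau)^{|A|}$. This gives \eqref{eq:wegner}.

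Put $\delta=\tau^{-1/d}$ and $k=\lceil\ln\frac1T\rceil$. Call $\omega$ \emph{crowded} if some closed ball of radius $\delta$ with center in $Y$ contains at least $k$ sites with $|e_x(\omega)|\leq\tau$. Such a ball contains at most $C/\tau$ points of $X$, so by \eqref{eq:wegner},
$$
\mathbb E\,\mu(\omega\text{ is crowded})\leq|Y|\,\frac{(4C\kappa)^k}{k!}\lesssim T^d\,.
$$
Therefore the edges with a crowded end contribute $O(1)$ to the expectation of the right side of \eqref{eq:reduction}. Each of the remaining soft edges $a$ is adjacent to fewer than $2k$ soft edges $b$ with $|x_a-x_b|\leq\delta$. By greedy coloring, we can split the remaining soft edges into $2k$ sets to which Proposition \ref{counting} applies. Their total contribution is $O(k(\tau\delta)^{-d/3-\epsilon})$. Since $\tau\delta\geq T^{(d-1)/d}$, the theorem follows.
\end{proof}

\section{Lower bound}

In this section we construct potentials for which the first inequality in \eqref{eq:twosided} holds. We first treat a single cluster of traps of size about $1/T$ and then fill $\Lambda_\ell$ with copies of it. Throughout, $T$ is sufficiently small, and for $d=2$ we regard $\R^2$ as a plane in $\R^3$.

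For signed measures on $\R^3$ we write
$$
J(q,q'):=\iint\frac{dq(x)\,dq'(y)}{|x-y|}\,.
$$
We use two classical facts \cite[Chapter 9]{LiLo}. By Newton's theorem, a unit charge spread uniformly over the sphere $\{|x|=t\}$ has potential $\min\{|x|^{-1},t^{-1}\}$. Moreover, if $q$ has compact support and finite energy, and $\psi\in C_c^\infty(\R^3)$, then $J(q,q)\geq0$ and
\begin{equation}\label{eq:positivity}
\Big(\int\psi\,dq\Big)^2\leq\frac{J(q,q)}{4\pi}\int_{\R^3}|\nabla\psi|^2\,dx\,.
\end{equation}

\subsection{A cluster of traps}

Let
$$
L:=\lceil1/T\rceil\,,\qquad M:=\big\lfloor(L/\ln L)^{1/3}\big\rfloor\,,\qquad r:=\lfloor L/M\rfloor\,,\qquad m:=M^d\,,
$$
so that $1\leq TL\leq2$, $M^3\ln L\leq L$ and $r\geq L/(2M)$. The traps are the sets
$$
C_\alpha:=r\alpha+\Lambda_M\,,\qquad\alpha\in\Lambda_M\,.
$$
There are $m$ traps, each with $m$ sites, and their union $\Gamma$ is contained in $\Lambda_L$. For $\alpha\neq\gamma$ the convex hulls of $C_\alpha$ and $C_\gamma$ have distance at least $r|\alpha-\gamma|/2$. With $\nu_\alpha$ the uniform probability measure on $C_\alpha$, we define
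$$
\phi^0_x:=-\sum_{\gamma\neq\alpha}\int\frac{d\nu_\gamma(z)}{|x-z|}\qquad\text{for }x\in C_\alpha\,.
$$
We denote by $H^0$, $\mu^0$ and $\langle\cdot\rangle_0$ the energy, the Gibbs measure and the expectation for the system $(\Gamma,\phi^0)$.

A configuration is \emph{full} if it has exactly one point $y_\alpha$ in each $C_\alpha$. For a full configuration $y$ put
$$
U_\alpha(x):=\sum_{\gamma\neq\alpha}\Big(\frac1{|x-y_\gamma|}-\int\frac{d\nu_\gamma(z)}{|x-z|}\Big)\,.
$$
Then
\begin{equation}\label{eq:efull}
e_{y_\alpha}(y)=U_\alpha(y_\alpha)\,,\qquad e_x(y)=U_\alpha(x)+\frac1{|x-y_\alpha|}\quad\text{for }x\in C_\alpha\setminus\{y_\alpha\}\,.
\end{equation}
On the convex hull of $C_\alpha$, the term with index $\gamma$ in $U_\alpha$ is $O(Mr^{-2}|\alpha-\gamma|^{-2})$ and its gradient is $O(Mr^{-3}|\alpha-\gamma|^{-3})$. Since $d\leq3$, the sums of $|\alpha-\gamma|^{-p}$ over $\gamma\neq\alpha$ are $O(M)$, $O(\ln L)$ and $O(1)$ for $p=2$, $3$ and $4$, respectively. Therefore
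\begin{equation}\label{eq:Ubounds}
\max_{C_\alpha}|U_\alpha|\lesssim\frac{M^2}{r^2}\lesssim\frac1r\,,\qquad
\max_{C_\alpha}U_\alpha-\min_{C_\alpha}U_\alpha\lesssim\frac{M^2\ln L}{r^3}\lesssim T\,\frac{M^2}L\,.
\end{equation}

Let $\mathcal H$ be the set of functions $f$ that are harmonic in the ball $\{|x|<10L\}\subset\R^3$ and satisfy $|f|\leq1$ there. For these, $|\nabla f|\lesssim1/L$ on $\{|x|\leq5L\}$. We put
$$
F_f(\omega):=\sum_{x\in\omega}f(x)-\sum_\alpha\int f\,d\nu_\alpha\,.
$$
Finally, $\mathbf E$ denotes the expectation with respect to $\mu^0$, conditioned on the configuration being full.

\begin{lemma}\label{concentration}
There is an $\eta\lesssim(\ln L)^{-2}$ such that for all $\alpha$, all $f\in\mathcal H$ and all real $t$ with $|t|\geq1$,
$$
\mathbf E\,e^{tU_\alpha(y_\alpha)/T}\leq e^{\eta t^2}\qquad\text{and}\qquad\mathbf E\,e^{tF_f(y)}\leq e^{\eta t^2}\,.
$$
Moreover, $\mathbf E\,e^{F_f(y)^2}\lesssim1$.
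\end{lemma}

\begin{proof}
Given all the other points, the law of $y_\gamma$ is proportional to $e^{-U_\gamma/T}\nu_\gamma$. By \eqref{eq:Ubounds} its density with respect to $\nu_\gamma$ is $1+O(M^2/L)$. By averaging, the same is true if only some of the other points are given. Hence, if $f_\gamma$ is a function on $C_\gamma$ with $\int f_\gamma\,d\nu_\gamma=0$ and $|f_\gamma|\leq b_\gamma$, all these conditional expectations of $f_\gamma(y_\gamma)$ are $O(b_\gamma M^2/L)$.

Hoeffding's lemma \cite{Ho} says that if a random variable $\xi$ with $|\xi|\leq b$ has mean $\bar\xi$, then $e^{t\xi}$ has mean at most $e^{t\bar\xi+t^2b^2/2}$. Revealing the points one at a time, we obtain for $|t|\geq1$,
$$
\mathbf E\exp\Big(t\sum_\gamma f_\gamma(y_\gamma)\Big)\leq\exp\Big(Ct^2\sum_\gamma\Big(\frac{M^2}L\,b_\gamma+b_\gamma^2\Big)\Big)\,.
$$
The same bound holds conditionally on $y_\alpha$ if the sums are restricted to $\gamma\neq\alpha$. For $U_\alpha(y_\alpha)/T$ we can take $b_\gamma=CM^3L^{-1}|\alpha-\gamma|^{-2}$, and for $F_f$ we can take $b_\gamma=CM/L$. In both cases the sum on the right side is $O(M^6/L^2)=O((\ln L)^{-2})$. This proves the first two bounds. Choosing $t=\pm4u$, we see that the event $|F_f|>u$ has conditional probability at most $2e^{-2u^2}$ for $u\geq1$, which gives the last assertion.
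\end{proof}

\subsection{The energy of defects}

We now compare general configurations with full ones. Let $y$ be full, let $S\subset\Lambda_M$ and $Z\subset\bigcup_{\alpha\notin S}(C_\alpha\setminus\{y_\alpha\})$, and consider
\begin{equation}\label{eq:representation}
\omega=\{y_\alpha:\ \alpha\notin S\}\cup Z\,.
\end{equation}
Thus $s:=|S|$ is the number of empty traps and $k:=|Z|$ is the number of extra electrons in the other traps.

\begin{lemma}\label{defects}
If $k=0$, then
$$
H^0(\omega)-H^0(y)\geq-\sum_{\alpha\in S}U_\alpha(y_\alpha)+\frac{s(s-1)}{4L}\,.
$$
If $k\geq1$, then for every $f\in\mathcal H$,
$$
H^0(\omega)-H^0(y)\gtrsim\frac kM+\frac{(F_f(\omega)-F_f(y))^2}L\,.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:flip} and \eqref{eq:efull},
$$
H^0(\omega)-H^0(y)=\sum_{z\in Z}e_z(y)-\sum_{\alpha\in S}U_\alpha(y_\alpha)+W\,,
$$
where $W$ is the interaction energy of charges $+1$ at the points of $Z$ and charges $-1$ at the points $y_\alpha$, $\alpha\in S$. Since $\diam\Gamma\leq2L$, the case $k=0$ follows. Let $k\geq1$. By \eqref{eq:efull} and \eqref{eq:Ubounds},
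\begin{equation}\label{eq:defects}
H^0(\omega)-H^0(y)\geq\frac k{2M}-C\,\frac{k+s}r+W\,.
\end{equation}
Charges of opposite sign lie in different traps and so have distance at least $r/2$. We distinguish two cases, in terms of a large constant $A$.

Suppose that $s>AMk$. Then $W\geq s^2/(8L)-2ks/r$, and we have $k+s\leq2ks$ and $ks/r\leq2s^2/(AL)$. We fix $A$ so large that the right side of \eqref{eq:defects} is at least $k/(2M)+s^2/(16L)$. Since $|F_f(\omega)-F_f(y)|\leq k+s\leq2s$, this proves the claim.

Suppose that $s\leq AMk$. Following Onsager \cite{On}, we spread each charge uniformly over the sphere of radius $r/4$ around it, and we call the resulting signed measure $q$. By Newton's theorem, the interaction of opposite charges does not change and that of like charges does not increase. Subtracting the self-energies, we get
$$
W\geq\frac12J(q,q)-\frac{2(k+s)}r\,.
$$
The measure $q$ is supported in $\{|x|\leq3L\}$, and $\int f\,dq=F_f(\omega)-F_f(y)$ by the mean value property. We apply \eqref{eq:positivity} to $\psi=\chi f$, where $\chi$ is a cutoff function that equals $1$ on $\{|x|\leq3L\}$, vanishes outside $\{|x|\leq5L\}$ and satisfies $|\nabla\chi|\lesssim1/L$. This gives $J(q,q)\gtrsim(F_f(\omega)-F_f(y))^2/L$. Finally,
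$$
\frac{k+s}r\lesssim\frac{M^2k}L\leq\frac k{M\ln L}\,,
$$
so for small $T$ the negative terms are absorbed by $k/(2M)$.
\end{proof}

Let $\mathcal E$ be the set of all edges $(y\setminus\{y_\alpha\},y)$ with $y$ full and $\alpha\in\Lambda_M$. Every configuration is an end of at most $m$ edges in $\mathcal E$.

\begin{proposition}\label{cluster}
We have $\sum_{a\in\mathcal E}w_{\mu^0}(a)\gtrsim m$. Moreover, there is a constant $c_0>0$ such that for all $f\in\mathcal H$,
\begin{equation}\label{eq:subgaussian}
\Big\langle\exp\big(c_0(F_f-\langle F_f\rangle_0)^2\big)\Big\rangle_0\lesssim1\,.
\end{equation}
\end{proposition}

\begin{proof}
We write $F=F_f$ and claim that, for a small constant $0<c\leq\frac1{32}$,
\begin{equation}\label{eq:claim}
\big\langle e^{cF^2}\big\rangle_0\lesssim\mu^0(\mathrm{full})\,.
\end{equation}
A configuration with $s$ empty traps has at least $m^s$ representations \eqref{eq:representation}, because $y_\alpha$ is arbitrary for $\alpha\in S$. Hence $\langle e^{cF^2}\rangle_0/\mu^0(\mathrm{full})$ is at most
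$$
\mathbf E\bigg[e^{2cF(y)^2}\sum_{S,Z}m^{-s}\exp\Big(2c\,(F(\omega)-F(y))^2-\frac{H^0(\omega)-H^0(y)}T\Big)\bigg]\,.
$$
Consider first the terms with $k=0$, for which $|F(\omega)-F(y)|\leq s$. By H\"older's inequality and Lemma \ref{concentration},
$$
\mathbf E\Big[e^{2cF(y)^2}\prod_{\alpha\in S}e^{U_\alpha(y_\alpha)/T}\Big]
\leq\big(\mathbf E\,e^{4cF(y)^2}\big)^{\frac12}\prod_{\alpha\in S}\big(\mathbf E\,e^{2sU_\alpha(y_\alpha)/T}\big)^{\frac1{2s}}\lesssim e^{2\eta s^2}.
$$
We have $2c+2\eta\leq\frac18$, so by Lemma \ref{defects} these terms contribute at most a constant times
$$
\sum_Sm^{-s}e^{(2c+2\eta)s^2-s(s-1)/8}\leq\big(1+e^{1/8}/m\big)^m\lesssim1\,.
$$
For $k\geq1$ and small $c$, Lemma \ref{defects} bounds the exponential in the sum over $S,Z$ by $e^{-c'kL/M}$ with a constant $c'>0$. There are at most $L^{dk}$ sets $Z$ with $k$ elements. These terms therefore contribute at most a constant times
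$$
(1+1/m)^m\sum_{k\geq1}\big(L^de^{-c'L/M}\big)^k\lesssim1\,.
$$
This proves \eqref{eq:claim}.

From \eqref{eq:claim} we get $|\langle F\rangle_0|\lesssim1$, and then \eqref{eq:subgaussian} with $c_0=c/2$. Taking $f=0$ in \eqref{eq:claim} gives $\mu^0(\mathrm{full})\gtrsim1$. By Jensen's inequality and Lemma \ref{concentration},
\[
\sum_{a\in\mathcal E}w_{\mu^0}(a)\geq\mu^0(\mathrm{full})\sum_\alpha\mathbf E\,e^{-|U_\alpha(y_\alpha)|/T}\geq\mu^0(\mathrm{full})\,\frac m{2e^\eta}\gtrsim m\,.\qedhere
\]
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main}}

The interaction between different copies of the cluster is not absolutely summable. We control it by the positivity of the Coulomb energy and two standard facts about the relative entropy $K(\nu|\nu')=\sum\nu\ln(\nu/\nu')$ of probability measures on a finite set \cite[Chapter 4]{BoLuMa}. These are the entropy inequality, valid for any function $\Phi$, and Pinsker's inequality:
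\begin{equation}\label{eq:entropy}
\int\Phi\,d\nu\leq K(\nu|\nu')+\ln\int e^\Phi\,d\nu'\,,\qquad\|\nu-\nu'\|_{\ell^1}^2\leq2K(\nu|\nu')\,.
\end{equation}

Let $R=BL$, where $B\geq60$ is an integer that will be chosen depending only on $d$, and let $\ell\geq R$. The $N=\lfloor\ell/R\rfloor^d$ clusters $\Gamma_j=\Gamma+Rj$, $j\in\Lambda_{\lfloor\ell/R\rfloor}$, are contained in $\Lambda_\ell$. Let $X$ be their union. We transfer $H^0$, $\mu^0$ and $\mathcal E$ to each $\Gamma_j$ by translation. For $\omega\subset X$ put $\omega_j=\omega\cap\Gamma_j$ and
$$
q_j:=\sum_{x\in\omega_j}\delta_x-\sum_{x\in\Gamma_j}\mu^0(x\text{ is occupied})\,\delta_x\,.
$$
Up to an additive constant, the function
$$
\sum_jH^0(\omega_j)+\frac12\sum_jV_j\,,\qquad\text{where}\quad V_j:=\sum_{i\neq j}J(q_i,q_j)\,,
$$
is of the form \eqref{eq:H}. This defines the potential $\phi$ on $X$.

Let $\mu_j$ be the conditional law of $\omega_j$ given all $\omega_i$ with $i\neq j$, and let $K_j=K(\mu_j|\mu^0)$. We have $\mu_j=z_j^{-1}e^{-V_j/T}\mu^0$ with a normalization factor $z_j$. As a function of $\omega_j$, the energy $V_j$ has mean zero under $\mu^0$, so $z_j\geq1$ by Jensen's inequality. Consequently,
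\begin{equation}\label{eq:Kj}
\langle K_j\rangle\leq-T^{-1}\langle V_j\rangle\,.
\end{equation}

Let $d\xi$ be the normalized surface measure on the sphere $\{|\xi|=R/3\}\subset\R^3$, let
$$
p(x,\xi):=\frac{|\xi|\,(|\xi|^2-|x|^2)}{|x-\xi|^3}
$$
be the Poisson kernel, and put $h_j(\xi):=\int p(x-Rj,\xi)\,dq_j(x)$. Let $\tilde q_j$ be the translate by $Rj$ of the measure $h_j\,d\xi$. By Poisson's formula, $\tilde q_j$ and $q_j$ have the same potential outside the closed ball of radius $R/3$ around $Rj$. These balls are disjoint, so $J(q_i,q_j)=J(\tilde q_i,\tilde q_j)$ for $i\neq j$. Since $\sum_j\tilde q_j$ has nonnegative energy,
\begin{equation}\label{eq:balayage}
-\sum_jV_j\leq\sum_jJ(\tilde q_j,\tilde q_j)\leq\frac3R\sum_j\int h_j(\xi)^2\,d\xi\,.
\end{equation}
In the last step we used $2h_j(\xi)h_j(\xi')\leq h_j(\xi)^2+h_j(\xi')^2$ and Newton's theorem.

Since $R/3\geq20L$, the function $f=\frac16p(\cdot,\xi)$ belongs to $\mathcal H$. Moreover, $\frac16h_j(\xi)=F_f(\omega_j-Rj)-\langle F_f\rangle_0$. Thus \eqref{eq:subgaussian} and the first inequality in \eqref{eq:entropy} give $\langle h_j(\xi)^2\rangle\lesssim\langle K_j\rangle+1$. Combining this with \eqref{eq:Kj}, \eqref{eq:balayage} and $TR\geq B$, we arrive at
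$$
\sum_j\langle K_j\rangle\leq\frac CB\sum_j\big(\langle K_j\rangle+1\big)
$$
with $C$ independent of $B$. For $B\geq2C$ it follows that $\sum_j\langle K_j\rangle\leq2CN/B$, and then, by Pinsker's inequality,
$$
\sum_j\big\langle\|\mu_j-\mu^0\|_{\ell^1}\big\rangle\leq2N\sqrt{C/B}\,.
$$

The measure $\mu_j$ is a Gibbs measure on $\Gamma_j$ whose single-particle energies are the $e_x$ of the whole system. We apply the first inequality in \eqref{eq:edges} to it and keep only the edges in $\mathcal E$. Since each configuration is an end of at most $m$ of them,
$$
\sum_{x\in X}\big\langle e^{-|e_x|/T}\big\rangle\geq\sum_j\Big\langle\sum_{a\in\mathcal E}w_{\mu_j}(a)\Big\rangle
\geq N\sum_{a\in\mathcal E}w_{\mu^0}(a)-2mN\sqrt{C/B}\,.
$$
By Proposition \ref{cluster} we can fix $B$ so large that the right side is $\gtrsim Nm\gtrsim(\ell T)^dM^d$.

Finally, we extend $\phi$ to $\Lambda_\ell$ by giving it a constant value on $\Lambda_\ell\setminus X$. As this value tends to $+\infty$, the Gibbs measure on $\Lambda_\ell$ converges to the one on $X$. Therefore
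$$
\sup_\phi\, g_T(\Lambda_\ell,\phi)\gtrsim T^{d-1}M^d\gtrsim T^{\frac{2d}3-1}\Big(\ln\frac1T\Big)^{-\frac d3}\,.
$$
This completes the proof of \eqref{eq:twosided}, and \eqref{eq:main} follows.
\qed

\appendix

\section{An inequality for two sequences}

Here we prove the estimate that was used in Lemma \ref{degree}. It is the step of the upper bound in which the exponent $\frac d3$ appears.

\begin{lemma}\label{sequences}
Let $d\in\{2,3\}$ and let $k_i^\pm\in\{0,\ldots,d\}$, $0\leq i<n$, satisfy \eqref{eq:ranks} for both signs and all $j\geq i+2$. Then
$$
\min\Big\{\sum_ik_i^+,\ \sum_ik_i^-\Big\}\leq\frac{dn}3+8d\,.
$$
\end{lemma}

\begin{proof}
We extend both sequences by zero to all $i\geq n$, which preserves \eqref{eq:ranks}, and we may assume that neither vanishes identically. Call them $k$ and $l$ in such a way that their last nonzero entries $k_p$ and $l_q$ satisfy $p\leq q$. Replacing the entries $k_i$ with $i\geq p-1$ by zero preserves \eqref{eq:ranks} and decreases $\sum k_i$ by at most $2d$. It is therefore enough to prove the bound $\frac{dn}3+6d$ under the assumption $p\leq q-2$.

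Suppose first that $2p\leq n+2$. For $5\leq i\leq p$ the first condition in \eqref{eq:ranks} gives
$$
2k_i+l_{2i-3}+l_{2i-2}\leq2d\,.
$$
The indices of $l$ that occur here are distinct and lie in $\{0,\ldots,n\}$. Bounding the remaining $l_j$ with $j\leq n$, as well as $k_0,\ldots,k_4$, by $d$, we obtain $2\sum k_i+\sum l_j\leq d(n+11)$. This implies the claim.

Suppose now that $2p>n+2$. Since $k_pl_q\neq0$, the second condition in \eqref{eq:ranks} gives $3p\leq2q+2\leq2n$. For $p+2\leq j<n$ we apply \eqref{eq:ranks} with $i=p$ and find that $l_j\leq d-1$, and that $l_j=0$ unless $2j\geq3p-2$. Thus
$$
\sum_{j\geq p+2}l_j\leq(d-1)\Big(n-\frac{3p}2+1\Big)\,.
$$
Moreover, $k_i+l_{i+2}\leq d$ for $4\leq i\leq p-1$. Bounding the at most $11$ remaining entries by $d$, we get $\sum_ik_i+\sum_{j\leq p+1}l_j\leq d(p+11)$. Adding the two estimates and using $d\leq3$ and $p\leq\frac{2n}3$, we conclude that
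$$
\sum_ik_i+\sum_jl_j\leq(d-1)n+\frac{3-d}2\,p+12d\leq\frac{2dn}3+12d\,.
$$
Hence one of the two sums is at most $\frac{dn}3+6d$.
\end{proof}

\end{document}
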